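\documentclass[12pt]{article}
\usepackage{a4wide}
\usepackage{amsthm}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{cite}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}{Problem}

\newcommand\dd{\,\mathrm{d}}
\newcommand\CC{{\mathbb C}}
\newcommand\EE{{\mathbb E}}
\newcommand\QQ{{\mathbb Q}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\MM{{\mathcal M}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Littlewood's problem modulo a prime\\ and the sharp generalized Hardy inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Wiener norm of a subset of a finite abelian group is the sum of the absolute values of its normalized Fourier coefficients.
We show that the Wiener norm of every set $A\subseteq\ZZ_p$, where $p$ is a prime and $|A|\le p/2$, is $\Omega(\log|A|)$.
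This bound is best possible and solves Littlewood's problem modulo a prime.

The same method yields the optimal constant $\pi$ in the inequality of McGehee, Pigno and Smith.
In particular, the exponential sum of any set of $N$ integers has $L_1$-norm at least $\frac{1}{\pi}\log N$.
For sets of diameter $N^{1+o(1)}$, we obtain the conjectured leading constant $4/\pi^2$.
\end{abstract}

\section{Introduction}
\label{sec:intro}

How small the Fourier transform of a set can be is a classical question in harmonic analysis and additive combinatorics.
Littlewood~\cite{HarL48} conjectured that every set $A$ of $N$ integers satisfies
\begin{equation}
\int_0^1\Big|\sum_{a\in A}e^{2\pi i a\theta}\Big|\dd\theta\ge c\log N
\label{eq:littlewood}
\end{equation}
for an absolute constant $c>0$.
This was proven in 1981 by Konyagin~\cite{Kon81} and, independently, by McGehee, Pigno and Smith~\cite{McgPS81},
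who derived it from a generalization of Hardy's inequality.
The strong form of the conjecture asserts that the integral is minimized by arithmetic progressions,
for which it equals $(4/\pi^2+o(1))\log N$; note that $4/\pi^2\approx 0.405$.
Stegeman~\cite{Ste82} and Yabuta~\cite{Yab82} established \eqref{eq:littlewood} with $c\approx 0.129$,
and Bloom and Green~\cite{BloG26} recently obtained $c\approx 0.171$ for large $N$.

Our main topic is the analogous question for the cyclic group $\ZZ_p$ of prime order.
The \emph{Wiener norm} of a function $g:\ZZ_p\to\CC$ is
\[\|g\|_W=\frac{1}{p}\sum_{\xi\in\ZZ_p}\Big|\sum_{a\in\ZZ_p}g(a)e^{-2\pi i a\xi/p}\Big|.\]
Littlewood's problem modulo a prime, whose dense case is also known as the Littlewood--Gowers problem, asks the following:
\emph{Does every set $A\subseteq\ZZ_p$ with $|A|\le p/2$ satisfy $\|1_A\|_W=\Omega(\log|A|)$?}
The proofs of \eqref{eq:littlewood} do not transfer to $\ZZ_p$, which has neither an invariant order nor a non-trivial proper subgroup.
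For sets of density close to $1/2$,
Green and Konyagin~\cite{GreK09} proved the lower bound $(\log p)^{1/3-o(1)}$,
and Sanders~\cite{San07} improved it to $(\log p)^{1/2-o(1)}$.
Konyagin and Shkredov~\cite{KonS15} gave a positive answer for very small sets,
namely those with at most $\exp\big((\log p/\log\log p)^{1/3}\big)$ elements.
For sets of arbitrary size, Schoen~\cite{Sch17} obtained a lower bound that is a small power of $\log|A|$,
and the best bound that we are aware of, $(\log|A|)^{1/4-o(1)}$, follows from the work of Sanders~\cite{San20}.

We answer the question in the affirmative for sets of all sizes (Theorem~\ref{thm:prime}):
every non-empty set $A\subseteq\ZZ_p$ with $|A|\le p/2$ satisfies
\[\|1_A\|_W\ge\frac{\log|A|}{2100}.\]
We then return to the integers and show (Theorem~\ref{thm:hardy}) that
\[\sum_{j=1}^N\frac{|c_j|}{j-1/2}\le\pi\int_0^1\Big|\sum_{j=1}^N c_je^{2\pi i a_j\theta}\Big|\dd\theta\]
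for all integers $a_1<\cdots<a_N$ and all complex numbers $c_1,\ldots,c_N$.
This is the inequality of McGehee, Pigno and Smith with the best possible constant,
and it gives \eqref{eq:littlewood} with $c=1/\pi\approx 0.318$.
Finally, we prove \eqref{eq:littlewood} with $c=4/\pi^2-o(1)$ for sets of diameter $N^{1+o(1)}$ (Theorem~\ref{thm:dense}).
We do not prove the strong form of Littlewood's conjecture in general.

Our approach has a parallel in the work of Grzesik, Il'kovi\v{c}, Kielak and Kr\'al'~\cite{GrzIKK23} on quasirandom tournaments.
They expand the density of an oriented cycle in $1/2+U$, where $U$ is an antisymmetric kernel, as a sum over subgraphs.
Antisymmetry removes the odd terms,
and the densities that remain are non-negative and governed by the spectrum of $-U^2$.
We expand $\det(I+xU)$, where $U$ is the antisymmetric adjacency matrix of an oriented bipartite Cayley graph of $A$.
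The spectrum of $-U^2$ now encodes the Fourier transform of $A$,
and the surviving terms of the expansion are squares of integers, so it suffices to show that many of them are non-zero.
The passage from the determinant to the sum of the singular values is Coulson's integral formula~\cite{Cou40},
a standard tool in the study of graph energy; see~\cite{DenLSS18} for the related problem of minimizing the energy of a tournament.

We fix notation and derive the expansion in Section~\ref{sec:prelim}.
In Section~\ref{sec:general}, we describe the integer-valued functions on a finite abelian group for which the determinant is small,
and we deduce the main result in Section~\ref{sec:prime}.
Section~\ref{sec:integers}, which depends on Section~\ref{sec:prelim} only, deals with sets of integers.
Section~\ref{sec:concl} discusses what is left open.

\section{Preliminaries}
\label{sec:prelim}

All logarithms are natural.
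If $T$ is a matrix, then $T[R,C]$ is its submatrix with rows in $R$ and columns in $C$;
the $0\times 0$ matrix has determinant one.
A \emph{$\rho$-random} subset of a finite set contains each element independently with probability $\rho$.

Let $G$ be a finite abelian group of order $n$ and let $g:G\to\CC$.
For a character $\gamma$ of $G$, we set $\widehat g(\gamma)=\sum_{a\in G}g(a)\overline{\gamma(a)}$, and we define
\[\|g\|_W=\frac{1}{n}\sum_{\gamma}|\widehat g(\gamma)|
\qquad\mbox{and}\qquad
F_g(x)=\frac{1}{n}\sum_{\gamma}\log\left(1+x^2|\widehat g(\gamma)|^2\right).\]
We write $T_g$ for the $G\times G$ matrix with entries $T_g(r,c)=g(c-r)$.
The characters form an orthogonal basis of eigenvectors of $T_g$, and its singular values are the numbers $|\widehat g(\gamma)|$.
In particular, $\rank T_g=|\supp\widehat g|$.

Similarly, if $f$ is a Laurent polynomial with complex coefficients, we define
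\[\|f\|_1=\int_0^1|f(e^{2\pi i\theta})|\dd\theta
\qquad\mbox{and}\qquad
F_f(x)=\int_0^1\log\left(1+x^2|f(e^{2\pi i\theta})|^2\right)\dd\theta.\]
Neither quantity changes when $f(z)$ is replaced with $z^kf(z)$ or with $f(1/z)$.
Since $\int_0^\infty x^{-2}\log(1+x^2s^2)\dd x=\pi s$ for every $s\ge 0$,
we have the following form of Coulson's formula.

\begin{proposition}
\label{prop:coulson}
Every function $g$ on a finite abelian group and every Laurent polynomial $f$ satisfy
\[\|g\|_W=\frac{1}{\pi}\int_0^\infty\frac{F_g(x)}{x^2}\dd x
\qquad\mbox{and}\qquad
\|f\|_1=\frac{1}{\pi}\int_0^\infty\frac{F_f(x)}{x^2}\dd x.\]
\end{proposition}

Hence, to get a lower bound of order $\log N$ on one of the norms,
it is enough to show that $F_g(x)$ or $F_f(x)$ is $\Omega(x)$ for $x$ between roughly $1/N$ and $1$.

\subsection{Expansion of the determinant}

With a complex matrix $T$, we associate the matrix
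\[U=\begin{pmatrix}0&T\\-T^*&0\end{pmatrix},\]
which is antisymmetric when $T$ is real.
For a set $R$ of rows of $T$, let $\Gamma(R)$ be the Gram determinant of these rows.
All our results rest on the following identity.

\begin{proposition}
\label{prop:expand}
Every complex matrix $T$ and every real $x$ satisfy
\begin{equation}
\det(I+x^2TT^*)=\det(I+xU)=\sum_{|R|=|C|}x^{2|R|}\left|\det T[R,C]\right|^2=\sum_R x^{2|R|}\Gamma(R),
\label{eq:expand}
\end{equation}
where $R$ and $C$ range over sets of rows and sets of columns, respectively.
If $T=T_g$ for a function $g$ on an abelian group of order $n$, then the common value is $e^{nF_g(x)}$.
\end{proposition}

\begin{proof}
The first equality is the Schur complement formula.
Next, $\det(I+xU)$ is the sum of all principal minors of $xU$.
The principal submatrix of $U$ indexed by $R$ and $C$ has rank at most $2\min\{|R|,|C|\}$,
so its determinant vanishes unless $|R|=|C|$; in particular, all terms of odd order vanish.
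If $|R|=|C|$, then its determinant is $|\det T[R,C]|^2$.
The last equality is the Cauchy--Binet formula.
The final claim holds as the eigenvalues of $T_gT_g^*$ are the numbers $|\widehat g(\gamma)|^2$.
\end{proof}

For integer matrices, the determinant in \eqref{eq:expand} controls the rank of a random submatrix.

\begin{lemma}
\label{lm:rank}
Let $G$ be an abelian group of order $n$, $g:G\to\ZZ$ and $\rho\in(0,1]$.
If $R$ and $C$ are independent $\rho$-random subsets of $G$, then
\[\EE\rank T_g[R,C]\le\frac{nF_g(\rho)}{\log 2}.\]
\end{lemma}

\begin{proof}
Let $B=T_g[R,C]$, and let $Q$ be the sum of the squares of all minors of $B$, including the empty one.
Choose $\rank B$ linearly independent rows of $B$.
Each subset of them is the row set of a non-singular square submatrix, whose determinant is a non-zero integer.
Hence, $Q\ge 2^{\rank B}$.
A fixed $k\times k$ submatrix of $T_g$ is contained in $B$ with probability $\rho^{2k}$,
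and so $\EE Q=e^{nF_g(\rho)}$ by Proposition~\ref{prop:expand}.
Jensen's inequality now yields $2^{\EE\rank B}\le e^{nF_g(\rho)}$.
\end{proof}

\section{General analysis}
\label{sec:general}

The goal of this section is to show that if $F_g(\rho)$ is much smaller than $\rho$ for a single value of $\rho$,
then $g$ is the sum of a function with small support and a function whose Fourier transform has small support.
The first step applies to arbitrary matrices.
It reconstructs a matrix from a random submatrix, in the spirit of testing for low rank~\cite{KraS03}.

\begin{lemma}
\label{lm:split}
Let $T$ be a rational $n\times n$ matrix, $\rho\in(0,1]$ and $\varepsilon>0$.
Suppose that $\EE\rank T[R,C]\le\varepsilon\rho n$ for independent $\rho$-random sets $R$ and $C$.
Then there exist a set $X$ of rows and a set $Y$ of columns, each of size at least $(1-9\varepsilon)n$,
and rational matrices $M$ and $S$ with $T[X,Y]=M+S$ such that
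\begin{itemize}
\item the rank of $M$ is at most $9\varepsilon\rho n$, and
\item each row and each column of $S$ has at most $2/\rho$ non-zero entries.
\end{itemize}
\end{lemma}

\begin{proof}
Set $\tau=\rho/2$.
We start with an observation on arbitrary vectors $v_1,\ldots,v_n$.
Let $J$ be a $\tau$-random set of indices and let $V_J$ be the span of the vectors $v_j$, $j\in J$.
At most $\dim V_J$ indices $j\in J$ satisfy $v_j\notin V_{J\setminus\{j\}}$.
The event $v_j\notin V_{J\setminus\{j\}}$ is independent of the event $j\in J$, and it occurs whenever $v_j\notin V_J$.
It follows that
\begin{equation}
\EE\,|\{j: v_j\notin V_J\}|\le\frac{\EE\dim V_J}{\tau}.
\label{eq:span}
\end{equation}

Let $R_1$ and $C_1$ be independent $\tau$-random sets of rows and columns, and let $B=T[R_1,C_1]$.
Let $X_0$ be the set of rows $r$ such that $T[r,C_1]$ is in the row space of $B$,
and let $Y_0$ be the set of columns $c$ such that $T[R_1,c]$ is in the column space of $B$.
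Choose a rational matrix $B^-$ with $BB^-B=B$, and define
\[M_0=T[X_0,C_1]\,B^-\,T[R_1,Y_0]\qquad\mbox{and}\qquad S_0=T[X_0,Y_0]-M_0.\]
The rows of $T[X_0,C_1]$ are in the row space of $B$, and so $\rank M_0\le\rank B$.
Call a row \emph{bad} if it is not in $X_0$ or if it has more than $1/\tau$ non-zero entries in $S_0$.
Bad columns are defined analogously.

To bound the number of bad rows,
let $C_2$ be a further independent $\tau$-random set of columns and let $C'=C_1\cup C_2$.
Call a row $r$ \emph{new} if $T[r,C']$ is not in the row space of $T[R_1,C']$.
We claim that, for fixed $R_1$ and $C_1$, each bad row $r$ is new with probability at least $1/2$.
If $r\notin X_0$, then $r$ is always new.
If $r\in X_0$, then with probability at least $1-(1-\tau)^{1/\tau}>1/2$
the set $C_2$ contains a column $c\in Y_0$ with $S_0(r,c)\ne 0$.
Suppose that this happens and $r$ is not new.
Then $T[r,C']=uT[R_1,C']$ for a row vector $u$, and $T[R_1,c]=Bv$ for a column vector $v$.
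We obtain that
\[M_0(r,c)=uBB^-Bv=uBv=uT[R_1,c]=T(r,c),\]
which contradicts $S_0(r,c)\ne 0$. This proves the claim.

The set $C'$ is independent of $R_1$ and contains each column independently with probability at most $\rho$.
Hence, $\EE\rank T[R_1,C']\le\varepsilon\rho n$,
and \eqref{eq:span} applied for each fixed $C'$ shows that the expected number of new rows is at most $2\varepsilon n$.
By the claim, the expected number of bad rows is at most $4\varepsilon n$,
and the same holds for columns by symmetry.
Since $\EE\rank B\le\varepsilon\rho n$, there is a choice of $R_1$ and $C_1$ for which
the number of bad rows, the number of bad columns and $\rho^{-1}\rank B$ sum to at most $9\varepsilon n$.
Take $X$ and $Y$ to be the rows and the columns that are not bad, $M=M_0[X,Y]$ and $S=S_0[X,Y]$.
\end{proof}

We next show that if $T$ is invariant under translations, then so is a large part of $S$.
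The proof combines a matrix counterpart of the uncertainty principle~\cite{DonS89}
with a majority argument of the kind used in linearity testing~\cite{BluLR93}.

\begin{lemma}
\label{lm:invariant}
Let $G$ be an abelian group of order $n$, $g:G\to\ZZ$ and $\rho\in(0,1]$,
and let $X,Y\subseteq G$ be sets of size at least $49n/50$.
Suppose that $T_g[X,Y]=M+S$ for rational matrices $M$ and $S$ such that $\rank M\le\rho n/50$ and
each row and each column of $S$ has at most $2/\rho$ non-zero entries.
Then there exist $X'\subseteq X$ with $|X'|\ge n/2$ and $\sigma:G\to\QQ$ with $|\supp\sigma|\le 4/\rho$ such that
$S[X',Y]=T_\sigma[X',Y]$.
\end{lemma}

\begin{proof}
Say that $r,r'\in G$ are \emph{consistent} if both belong to $X$ and
$S(r,r+d)=S(r',r'+d)$ for every $d\in G$ such that $r+d\in Y$ and $r'+d\in Y$.

Fix $t\in G$, and consider the matrix with rows in $X\cap(X-t)$, columns in $Y\cap(Y-t)$ and entries
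\[S(r+t,c+t)-S(r,c)=M(r,c)-M(r+t,c+t);\]
the equality holds as $T_g(r+t,c+t)=T_g(r,c)$.
The left side shows that each column of this matrix has at most $4/\rho$ non-zero entries,
and the right side shows that its rank is at most $\rho n/25$.
Choose columns that form a basis of its column space.
Each non-zero row has a non-zero entry in one of these columns, and so there are at most $4n/25$ non-zero rows.
If $r$ indexes a zero row, then $r$ and $r+t$ are consistent.
Since at most $n/25$ elements of $G$ are outside $X\cap(X-t)$,
there are at most $n/5$ elements $r$ such that $r$ and $r+t$ are not consistent.

Summing over $t$, we get that at most $n^2/5$ ordered pairs are not consistent.
Let $X'$ be the set of those $r$ that are consistent with all but at most $2n/5$ elements of $G$.
Note that $X'\subseteq X$ and $|X'|\ge n/2$.

Fix $d\in G$.
At least $|X'|-n/50\ge|X'|/2$ elements $r\in X'$ satisfy $r+d\in Y$.
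If $r_1$ and $r_2$ are two of them, then there exists $r'$ that is consistent with both and satisfies $r'+d\in Y$,
because $2/5+2/5+1/50<1$.
Hence, $S(r_1,r_1+d)=S(r_2,r_2+d)$, and we define $\sigma(d)$ to be this common value.
It follows that $S[X',Y]=T_\sigma[X',Y]$.
This matrix has at most $2|X'|/\rho$ non-zero entries, and each $d\in\supp\sigma$ accounts for at least $|X'|/2$ of them.
Therefore, $|\supp\sigma|\le 4/\rho$.
\end{proof}

We can now prove the main result of this section.

\begin{theorem}
\label{thm:structure}
Let $G$ be an abelian group of order $n$, $g:G\to\ZZ$ and $\rho\in(0,1]$.
If $F_g(\rho)\le\rho/650$, then there exist functions $\sigma,h:G\to\QQ$ such that
\[g=\sigma+h,\qquad|\supp\sigma|\le\frac{4}{\rho}\qquad\mbox{and}\qquad|\supp\widehat h|\le\frac{\rho n}{24}.\]
\end{theorem}

\begin{proof}
Since $650\log 2>450$, Lemma~\ref{lm:rank} implies that
$T_g$ satisfies the assumption of Lemma~\ref{lm:split} with $\varepsilon=1/450$.
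Let $X$, $Y$, $M$ and $S$ be given by that lemma,
let $X'$ and $\sigma$ be given by Lemma~\ref{lm:invariant}, and set $h=g-\sigma$.
The matrix $T_h[X',Y]$ is equal to $M[X',Y]$, and so its rank is at most $\rho n/50$.

Let $k=|\supp\widehat h|=\rank T_h$, and let $T_h[R,C]$ be a non-singular $k\times k$ submatrix.
The submatrix $T_h[R+t,C+t]$ is non-singular for every $t\in G$, and averaging over $t$ gives one with
\[|(R+t)\setminus X'|+|(C+t)\setminus Y|\le\frac{k}{2}+\frac{k}{50}=\frac{13k}{25}.\]
Deleting a row or a column decreases the rank by at most one.
Hence, $12k/25\le\rank T_h[X',Y]\le\rho n/50$, i.e., $k\le\rho n/24$.
\end{proof}

\section{Groups of prime order}
\label{sec:prime}

If the order of the group is a prime, then the function $h$ in Theorem~\ref{thm:structure} has to be constant.
This gives our main result, which holds for all integer-valued functions.

\begin{theorem}
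\label{thm:prime}
Let $p$ be a prime and $N$ a positive integer.
If $g:\ZZ_p\to\ZZ$ differs from every constant function in at least $N$ points, then
\[\|g\|_W\ge\frac{\log N}{2100}.\]
In particular, $\|1_A\|_W\ge(\log|A|)/2100$ for every non-empty $A\subseteq\ZZ_p$ with $|A|\le p/2$.
\end{theorem}

\begin{proof}
Fix such a function $g$.
Fourier inversion gives $\|g\|_W\ge\max|g|\ge 1$, so we may assume that $\log N>2100$.
We claim that
\begin{equation}
F_g(\rho)>\frac{\rho}{650}\qquad\mbox{for every }\rho\in(4/N,1].
\label{eq:scale}
\end{equation}
Suppose that this fails for some $\rho$, and let $g=\sigma+h$ be as in Theorem~\ref{thm:structure}.
As $|\supp\widehat h|\le p/24<p-1$,
the rational polynomial $\sum_{a=0}^{p-1}h(a)z^a$ vanishes at a primitive $p$-th root of unity.
Hence, it is a multiple of the irreducible polynomial $1+z+\cdots+z^{p-1}$, i.e., $h$ is constant.
So, $g$ differs from a constant function in at most $4/\rho<N$ points, which is impossible.

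Proposition~\ref{prop:coulson} and \eqref{eq:scale} yield that
\[\|g\|_W\ge\frac{1}{650\pi}\int_{4/N}^1\frac{\dd\rho}{\rho}\ge\frac{\log N-\log 4}{2043}\ge\frac{\log N}{2100},\]
where the last inequality uses $\log N>2100$.
\end{proof}

An arithmetic progression of length $N\ge 2$ in $\ZZ_p$ has Wiener norm $O(\log N)$,
so Theorem~\ref{thm:prime} is tight up to the constant factor for every $N\le p/2$.

\section{Sets of integers}
\label{sec:integers}

The order of the integers allows us to estimate the last sum in \eqref{eq:expand} much more precisely,
and with no assumption on the coefficients.

\begin{lemma}
\label{lm:recursion}
Let $f(z)=\sum_{j=1}^Nc_jz^{a_j}$, where $a_1<\cdots<a_N$ are integers and $c_1,\ldots,c_N\in\CC$.
For every $x>0$, the number $s=F_f(x)$ satisfies
\begin{equation}
e^s-1\ge x^2\sum_{j=1}^N|c_j|^2e^{-(j-1)s}.
\label{eq:recursion}
\end{equation}
\end{lemma}

\begin{proof}
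Fix $x>0$. We may assume that $a_1=0$.
As functions of $s\ge 0$, the left side of \eqref{eq:recursion} increases from zero to infinity and the right side is non-increasing.
So, it is enough to show that $F_f(x)\ge\log\lambda$, where $\lambda\ge 1$ is the unique solution of
\[\lambda=1+x^2\sum_{j=1}^N|c_j|^2\lambda^{1-j}.\]

Let $n>a_N$, and let $g:\ZZ_n\to\CC$ be equal to $c_j$ at $a_j$ and to zero elsewhere.
We consider only the rows $0,\ldots,n-a_N-1$ of $T_g$.
Such a row $r$ has the entry $c_j$ in the column $r+a_j\le n-1$ and zeros elsewhere.
For a set $Z$ of these rows, define
\[\Delta(Z)=\sum_{R\subseteq Z}x^{2|R|}\Gamma(R).\]
We prove that $\Delta(Z)\ge\lambda^{|Z|}$ by induction on $|Z|$, starting with $\Delta(\emptyset)=1$.
Let $r$ be the smallest element of a non-empty set $Z$, let $Z'=Z\setminus\{r\}$, and let
\[Z_j=Z'\setminus\{r+a_j-a_i:i<j\}\qquad\mbox{for }j=1,\ldots,N.\]
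Note that $|Z_j|\ge|Z|-j$.
A row $r'>r$ can be non-zero in the column $r+a_j$ only if $r'+a_i=r+a_j$ for some $i<j$,
and so all rows in $Z_j$ are zero in this column.
Hence, for every $R\subseteq Z'$,
the squared distance of the row $r$ from the span of the rows in $R$ is at least the sum of $|c_j|^2$ over those $j$ with $R\subseteq Z_j$.
This means that
\[\Gamma(R\cup\{r\})\ge\Gamma(R)\sum_{j:\,R\subseteq Z_j}|c_j|^2.\]
Multiplying by $x^{2|R|+2}$ and summing over $R\subseteq Z'$, we obtain that
\begin{equation}
\Delta(Z)\ge\Delta(Z')+x^2\sum_{j=1}^N|c_j|^2\Delta(Z_j).
\label{eq:delete}
\end{equation}
By induction, the right side is at least $\lambda^{|Z|-1}+x^2\sum_j|c_j|^2\lambda^{|Z|-j}=\lambda^{|Z|}$, as claimed.

All terms in \eqref{eq:expand} are non-negative, and so $e^{nF_g(x)}\ge\lambda^{n-a_N}$.
Since $F_g(x)$ is a Riemann sum for $F_f(x)$, letting $n$ tend to infinity gives $F_f(x)\ge\log\lambda$.
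\end{proof}

The lemma yields the sharp form of the generalized Hardy inequality.

\begin{theorem}
\label{thm:hardy}
If $f(z)=\sum_{j=1}^Nc_jz^{a_j}$, where $a_1<\cdots<a_N$ are integers and $c_1,\ldots,c_N\in\CC$, then
\[\sum_{j=1}^N\frac{|c_j|}{j-1/2}\le\pi\|f\|_1.\]
In particular, $\|f\|_1\ge\frac{1}{\pi}\log N$ if $|c_j|\ge 1$ for every $j$.
\end{theorem}

\begin{proof}
For $s>0$, define
\[w(s)=\left(\frac{1}{1-e^{-s}}\sum_{j=1}^N|c_j|^2e^{-js}\right)^{1/2}.\]
Since $\sum_{j=1}^N e^{-(j-1)s}\le 1/(1-e^{-s})$,
the Cauchy--Schwarz inequality gives $w(s)\ge\sum_j|c_j|e^{-(j-1/2)s}$.
If $y>0$ and $F_f(1/y)<s$, then Lemma~\ref{lm:recursion} implies that
\[e^s-1>y^{-2}\sum_{j=1}^N|c_j|^2e^{-(j-1)s},\]
which is equivalent to $y>w(s)$.
Hence, $F_f(1/y)\ge s$ whenever $0<y\le w(s)$.
We substitute $x=1/y$ in Proposition~\ref{prop:coulson} and integrate over level sets to get
\[\pi\|f\|_1=\int_0^\infty F_f(1/y)\dd y\ge\int_0^\infty w(s)\dd s\ge\sum_{j=1}^N\frac{|c_j|}{j-1/2}.\qedhere\]
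\end{proof}

The constant $\pi$ is optimal already for $a_j=j-1$, which is the classical case of Hardy's inequality.
Indeed, as $t$ tends to one from below,
the $L_1$-norm of $1/(1-tz)$ is $(1/\pi+o(1))\log\frac{1}{1-t}$
and the sum $\sum_j t^{j-1}/(j-1/2)$ is $(1+o(1))\log\frac{1}{1-t}$,
so it suffices to consider long partial sums of the Taylor series of this function.

Theorem~\ref{thm:hardy} uses only one end of the sequence $a_1,\ldots,a_N$.
In the rest of the section, we gain the missing factor $4/\pi$ by using both.
We need the following consequence of Lemma~\ref{lm:recursion}.

\begin{lemma}
\label{lm:end}
Let $f$ be a Laurent polynomial, $m\ge 1$ and $b\in(0,1]$.
If the first $m$ or the last $m$ non-zero coefficients of $f$ have absolute value at least $b$,
then $F_f(x)\ge bx-x^2/2-1/m$ for every $x\ge 0$.
\end{lemma}

\begin{proof}
By symmetry, we may assume that the first $m$ coefficients have this property.
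Let $x>0$, $y=bx$ and $s=F_f(x)>0$. There is nothing to prove if $s\ge y$.
Otherwise, Lemma~\ref{lm:recursion} and the bounds $u/(1+u)\le 1-e^{-u}\le u$ for $u\ge 0$ imply that
\[e^ys^2\ge(e^s-1)(1-e^{-s})\ge y^2(1-e^{-ms})\ge\frac{y^2s}{s+1/m}.\]
Hence, $s+1/m\ge ye^{-y/2}\ge y-y^2/2\ge bx-x^2/2$.
\end{proof}

To separate the two ends, we use the Mahler measure
$\MM(P)=\exp\int_0^1\log|P(e^{2\pi i\theta})|\dd\theta$ of a polynomial $P$.
De Bruijn and Springer~\cite{BruS47} proved that all complex numbers $p_0,\ldots,p_D$ and $q_0,\ldots,q_D$ satisfy
\begin{equation}
\MM\left(\sum_{k=0}^D\binom{D}{k}p_kq_kz^k\right)\le
\MM\left(\sum_{k=0}^D\binom{D}{k}p_kz^k\right)\MM\left(\sum_{k=0}^D\binom{D}{k}q_kz^k\right).
\label{eq:composition}
\end{equation}
The splitting in the next lemma goes back to de Bruijn~\cite{Bru47},
and the first half of the proof establishes a special case of an inequality of Arestov~\cite{Are81}.

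\begin{lemma}
\label{lm:ends}
Let $P$ be a polynomial of degree $D\ge 1$, let $P_2=zP'/D$ and let $P_1=P-P_2$.
If $\omega$ is a uniformly random complex number of absolute value one, then
\[F_P(x)\ge\frac12\,\EE\big(F_{P_1}(x|1+\omega|)+F_{P_2}(x|1+\omega|)\big)\qquad\mbox{for every }x>0.\]
\end{lemma}

\begin{proof}
By scaling $P$, we may assume that $x=1$.
Fix $\omega$ and set $q_k=1+(\omega-1)k/D$.
The polynomial $\sum_k\binom{D}{k}q_kz^k=(1+z)^{D-1}(1+\omega z)$ has Mahler measure one.
For every $\zeta\in\CC$, multiplying the coefficient of $z^k$ in $P-\zeta$ by $q_k$ for each $k$ results in $P_1+\omega P_2-\zeta$.
So, \eqref{eq:composition} yields that
\[\log\MM(P_1+\omega P_2-\zeta)\le\log\MM(P-\zeta).\]
Let $\mu$ be the probability measure on $\CC$ with density $\pi^{-1}(1+|\zeta|^2)^{-2}$.
Jensen's formula shows that every $v\in\CC$ satisfies
\[2\int_{\CC}\log|v-\zeta|\dd\mu(\zeta)=\int_0^\infty\frac{\log\max\{|v|^2,u\}}{(1+u)^2}\dd u=\log(1+|v|^2).\]
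Hence, integrating the previous inequality with respect to $\mu$ gives $F_{P_1+\omega P_2}(1)\le F_P(1)$.

We now average over $\omega$.
For $u>v\ge 0$, the expectation of $\log(u+v\,\mathrm{Re}\,\omega)$ is equal to
that of $\frac12\log(u^2-v^2(\mathrm{Re}\,\omega)^2)$, and so it is non-increasing in $v$.
Using this, the bound $2|\alpha\beta|\le|\alpha|^2+|\beta|^2$ and the concavity of the logarithm,
we obtain for all $\alpha,\beta\in\CC$ that
\begin{align*}
\EE\log(1+|\alpha+\omega\beta|^2)
&=\EE\log\left(1+|\alpha|^2+|\beta|^2+2|\alpha\beta|\,\mathrm{Re}\,\omega\right)\\
&\ge\EE\log\left(1+\tfrac12(|\alpha|^2+|\beta|^2)|1+\omega|^2\right)\\
&\ge\tfrac12\,\EE\left(\log(1+|\alpha|^2|1+\omega|^2)+\log(1+|\beta|^2|1+\omega|^2)\right).
\end{align*}
It remains to set $\alpha=P_1(z)$ and $\beta=P_2(z)$ and to integrate over the unit circle.
\end{proof}

We now show that arithmetic progressions are asymptotically optimal among sets of almost linear diameter.

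\begin{theorem}
\label{thm:dense}
For every $\eta>0$, there exist $\delta>0$ and $N_0$ such that the following holds for all $N\ge N_0$.
If $a_1<\cdots<a_N$ are integers with $a_N-a_1\le N^{1+\delta}$ and $f(z)=\sum_{j=1}^Nz^{a_j}$, then
\[\|f\|_1\ge\left(\frac{4}{\pi^2}-\eta\right)\log N.\]
\end{theorem}

\begin{proof}
Let $\varepsilon=\min\{\eta,1\}/10$ and $L=\varepsilon^{-2}$, and assume that $N$ is large.
For a real $K\in[1,N/4]$, define
\[D(K)=a_{N+1-\lceil K\rceil}-a_{\lceil K\rceil}.\]
The function $D$ is non-increasing and its values are between $N/4$ and $N^{1+\delta}$.
Call $K\in[L,N/(4L)]$ \emph{good} if $D(LK)\ge(1-\varepsilon)D(K/L)$.
The following integral telescopes after the substitution $K=e^t$, which gives
\[\int_L^{N/(4L)}\log\frac{D(K/L)}{D(LK)}\,\frac{\dd K}{K}\le 2\log L\cdot\log(4N^\delta).\]
The logarithm in the integrand is non-negative, and it exceeds $\varepsilon$ when $K$ is not good.
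Hence, the set of good $K$ has measure at least
\begin{equation}
\log\frac{N}{4L^2}-\frac{2\log L}{\varepsilon}\log(4N^\delta)
\label{eq:good}
\end{equation}
with respect to $\dd K/K$.

Fix a good $K$, set $x=1/K$ and $k=\lceil K/L\rceil$, and let
\[P(z)=\sum_{j=k}^{N+1-k}z^{a_j-a_k},\]
which is a polynomial of degree $D=D(K/L)$.
Let $m=\lceil LK\rceil-k+1\ge LK/2$.
Since $K$ is good, the first $m$ exponents of $P$ are at most $\varepsilon D$ and the last $m$ are at least $(1-\varepsilon)D$.
A term $z^a$ of $P$ contributes $(1-a/D)z^a$ to the polynomial $P_1$ from Lemma~\ref{lm:ends} and $(a/D)z^a$ to $P_2$.
So, Lemma~\ref{lm:end} applies to both $P_1$ and $P_2$ with $b=1-\varepsilon$.
As $\EE|1+\omega|=4/\pi$ and $\EE|1+\omega|^2=2$, Lemma~\ref{lm:ends} implies that
\[F_P(x)\ge(1-\varepsilon)\frac{4x}{\pi}-x^2-\frac1m\ge\left((1-\varepsilon)\frac{4}{\pi}-3\varepsilon^2\right)x.\]

We next pass from $P$ to $f$.
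All $\alpha,\beta\in\CC$ satisfy $|\alpha+\beta|^2\le(1+\varepsilon)|\alpha|^2+(1+1/\varepsilon)|\beta|^2$, and therefore
\[\log(1+|\alpha+\beta|^2)\le(1+\varepsilon)\log(1+|\alpha|^2)+(1+1/\varepsilon)|\beta|^2.\]
The difference $f-z^{a_k}P$ is a sum of $2(k-1)\le 2K/L$ distinct powers of $z$.
Using Parseval's identity, we get that $F_P(x)\le(1+\varepsilon)F_f(x)+2(\varepsilon+\varepsilon^2)x$.
The two estimates on $F_P(x)$ combine to $F_f(1/K)\ge(4/\pi-10\varepsilon)/K$.

Proposition~\ref{prop:coulson} now yields that
$\|f\|_1$ is at least $4/\pi^2-10\varepsilon/\pi\ge 4/\pi^2-\eta/3$ times the quantity \eqref{eq:good}.
If $\delta$ is sufficiently small and $N$ is sufficiently large, then \eqref{eq:good} is at least $(1-\varepsilon)\log N$,
and the theorem follows.
\end{proof}

\section{Concluding remarks}
\label{sec:concl}

The constant in Theorem~\ref{thm:hardy} has a natural explanation in terms of tournaments.
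If $T$ is the upper triangular all-one matrix of order $m$,
which is the adjacency matrix of the transitive tournament with loops added,
then the determinants $\Delta_m=\det(I+x^2TT^*)$ satisfy $\Delta_m=\Delta_{m-1}+x^2\sum_{j=1}^m\Delta_{m-j}$.
This is the case of equality in \eqref{eq:delete} with all coefficients equal to one.
So, Lemma~\ref{lm:recursion} compares an arbitrary set of integers with the transitive tournament,
whose limit also attains the bound on the spectral radius used in~\cite{GrzIKK23}.

We have not tried to optimize the constant in Theorem~\ref{thm:prime},
and Lemmas~\ref{lm:split} and~\ref{lm:invariant} are unlikely to give its best value.
Over the integers, our results place the best asymptotic constant in \eqref{eq:littlewood} between $1/\pi$ and $4/\pi^2$.
The bound on the diameter in Theorem~\ref{thm:dense} is used only to ensure that most values of $K$ are good.
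Hence, the remaining difficulty comes from sets whose diameter keeps shrinking as their outer elements are removed.
By Proposition~\ref{prop:coulson}, a positive answer to the following question would imply the strong form of Littlewood's conjecture.

\begin{problem}
Let $f$ be a sum of $N$ distinct powers of $z$, and let $f_0=1+z+\cdots+z^{N-1}$.
Is it true that $F_f(x)\ge F_{f_0}(x)$ for every $x>0$?
\end{problem}

\end{document}
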